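\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\hel}{hel}
\newcommand{\bits}{\{0,1\}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\IP}{\mathrm{IP}}
\newcommand{\Rcc}{R^{\mathrm{cc}}}
\newcommand{\Rdt}{R^{\mathrm{dt}}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ang}[1]{\langle #1\rangle}

\title{A Multi-Round Lifting Theorem with a Constant-Size Gadget\\ and Some Consequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
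\maketitle

\begin{abstract}
The lower bound for Gap-Hamming-Distance says that, for this one problem,
communication is no more useful than sampling coordinates. A randomized lifting
theorem with a constant-size gadget would say the same for every problem.
Proving one is a central open question: the known theorems need gadgets that
grow with the input length.

We prove such a theorem, with quasi-polynomial loss, for any constant number of
rounds. For each $k$ there is a fixed inner product gadget such that every
$k$-round randomized protocol with $d$-bit messages can be simulated by a
randomized decision tree making $2^{O(\log^2 d)}$ queries in $k$ batches. Neither
the gadget nor the bound depends on the input length, and the result covers all
partial functions and relations. If each bit is instead encoded by a pair of bits
with constant correlation, then $d^{O(1)}$ queries suffice.

The proof is a round elimination lemma that makes no reference to the function
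being computed. It replaces the first message by a random sample of coordinates,
and keeps the lengths of all later messages unchanged.
\end{abstract}

\section{Introduction}

Brody and Chakrabarti~\cite{BC09} used round elimination to show that
constant-round protocols for Gap-Hamming-Distance need linear communication. They
read their problem as the two-party version of a query problem, that of
detecting the bias of a string, and conjectured that no protocol beats the
obvious sampling algorithm. The dependence on the number of rounds was improved
in~\cite{BCRVW10} and removed by Chakrabarti and Regev~\cite{CR12}. This paper is
about the principle behind that conjecture. Is a protocol \emph{always} a sampling
algorithm in disguise, even when each bit of the underlying string is cheap for
the players to learn?

\paragraph{The Problem.}
Let $f$ be a partial function on $\bits^n$ and let $g$ be a two-party Boolean
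function, called the gadget. In the problem $f\circ g$, Alice holds
$x_1,\dots,x_n$, Bob holds $y_1,\dots,y_n$, and they must compute $f(z)$, where
$z_j=g(x_j,y_j)$. A decision tree for $f$ gives a protocol for $f\circ g$. A
\emph{lifting theorem} is a converse. Our gadget is $\IP_r$, the inner product of
two $r$-bit strings modulo $2$.

We also study the encoding that underlies Gap-Hamming-Distance. In the
\emph{$\rho$-noisy XOR encoding} of $z$, the bits $x_j$ and $y_j$ are uniform, and
$x_j\oplus y_j=z_j$ with probability $(1+\rho)/2$, independently for each $j$.

\paragraph{Our Results.}
A $k$-round decision tree makes its queries in $k$ batches. Precise definitions
are in Section~\ref{sec:prelim}.

\begin{theorem}[Main Theorem, Informal]\label{thm:informal}
For every $k$ there are constants $r$ and $\rho>0$ with the following property.
Take a $k$-round randomized protocol with $d$-bit messages, and run it on a random
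encoding of $z$. One $k$-round randomized decision tree samples the transcript,
for every $z$, up to total variation distance $0.01$. It makes
\begin{enumerate}
\item $2^{O(\log^2 d)}$ queries, if $z$ is encoded by the gadget $\IP_r$;
\item $d^{O(1)}$ queries, if $z$ is given in the $\rho$-noisy XOR encoding.
\end{enumerate}
In particular, if $f$ needs $q$ randomized queries in $k$ rounds, then
$f\circ\IP_r$ needs $2^{\Omega(\sqrt{\log q})}$ bits in $k$ rounds.
\end{theorem}

The second part also shows that $k$-round query complexity and $k$-round
communication complexity are polynomially related when the gadget is a
Gap-Hamming problem of constant randomized cost (Corollary~\ref{cor:ghd}).

\paragraph{Motivation and Relation to Prior Work.}
G\"o\"os, Pitassi and Watson~\cite{GPW20} proved the first lifting theorem for
bounded-error protocols, using an index gadget of size $n^{O(1)}$. Chattopadhyay,
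Filmus, Koroth, Meir and Pitassi~\cite{CFKMP21} reduced the gadget to $O(\log n)$
bits, and their simulation preserves rounds. Manor and Meir~\cite{MM24} allow any
gadget whose discrepancy is a small enough inverse polynomial in $n$. These
theorems are tight, but they all need the discrepancy to vanish as $n$ grows. The
question of constant-size gadgets is singled out in \cite{CFKMP21} and
\cite{GSTW23}. Its strongest form would imply the linear bounds for both
disjointness and Gap-Hamming-Distance.

\begin{conjecture}\label{conj}
There is a fixed gadget $g$ such that, for every partial function $f$, the
randomized communication complexity of $f\circ g$ is at least a constant times the
randomized query complexity of $f$.
\end{conjecture}

With a constant-size gadget, earlier work lifts particular lower bound methods:
approximate degree~\cite{She11}, critical block sensitivity~\cite{GP18} and the
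classical adversary bound~\cite{ABK21}. For total functions these are polynomially
related to query complexity. For partial functions they can all be constant while
the query complexity is $n^{\Omega(1)}$, as happens for
Forrelation~\cite{AA18,ABK21}. Mande, Sanyal and Sherif~\cite{MSS22} treat one-way
protocols, for total functions or for deterministic protocols. As far as we know,
no subexponential simulation of randomized protocols was known for a constant-size
gadget and general partial functions, even for one round.

Theorem~\ref{thm:informal} falls short of Conjecture~\ref{conj} in two ways. The
gadget depends on the number of rounds, and the loss is quasi-polynomial instead of
constant. For the particular case of Gap-Hamming-Distance, it does not recover the
known linear bound.

\paragraph{Finer Points.}
The simulations cited above query the coordinates about which much has been said,
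and show that the others have no visible effect. With a constant gadget the second
step is false. If Alice announces the majority of her bits, she says almost nothing
about any one coordinate. Yet she may shift the sum of Bob's bits by a constant
fraction of a standard deviation, in a direction determined by all of $z$. A
simulation has to \emph{estimate} such effects by sampling.

We remove the influence of the first message one coordinate at a time. Usually we
discard the small bias that it puts on coordinate $j$. With small probability we
query $z_j$ and apply a magnified version of the bias directly to the later
messages. The two cases average to the right first-order effect.

The difficulty is that the bias on coordinate $j$ depends on Alice's other
coordinates. It may be large on a rare event, so that the important coordinates are
at locations the simulator does not know. We split Alice's distribution into
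pieces in which no rare event can be recognized from a noisy copy of her input.
Later messages see only such a copy, so they cannot find these locations either.
One entropy potential pays for the splitting and the sampling, and a second bounds
the total sensitivity of the later messages.

\paragraph{Connections to Recent Work.}
Round elimination goes back to Miltersen et al.~\cite{MNSW98}. Our splitting step
plays the role of the density-restoring partition of \cite{GLMWZ16,GPW20}, and of
the cleaning step in the work of Girish, Sinha, Tal and Wu on Fourier
growth~\cite{GSTW23}. It uses the description of strong data processing by convex
envelopes, due to Anantharam et al.~\cite{AGKN13}. Hadar et al.~\cite{HLPS19}
applied strong data processing to Gap-Hamming-Distance. Lemma~\ref{lem:blowup} is a
reverse hypercontractive form of the blowing-up lemma, in the spirit of
\cite{AGK76,MOS13,LvHV20}, and we prove it by a sequential coupling as in
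Marton~\cite{Mar86}. Recent composition theorems concern particular outer
functions, such as gap-majority~\cite{SY26}, and Pabbaraju~\cite{Pab26} lifts one
particular family of DNFs with a constant-size gadget.

\section{Basic Definitions, Notation and Preliminaries}\label{sec:prelim}

Logarithms are natural. Inner products and norms of functions on a finite set refer
to the uniform distribution, and $\|\cdot\|$ is the $L^2$ norm. A \emph{density} is
a nonnegative function $\phi$ of mean $1$, and $D(\phi)=\E[\phi\log\phi]$. For
distributions $P,Q$ we write $D(P\|Q)$ for relative entropy, and
$\hel^2(P,Q)=\sum(\sqrt P-\sqrt Q)^2$. The following bounds are standard.

\begin{fact}\label{fact:div}
We have $\|\phi-1\|^2/(2\|\phi\|_\infty)\le D(\phi)\le\|\phi-1\|^2$. Also,
$\hel^2(P,Q)\le\|P-Q\|_1$,
\[
\hel^2(P,Q)\le D(P\|Q)\le\sum\frac{(P-Q)^2}{Q},\qquad\text{and}\qquad
D(P\|Q)=O\Big(\log\frac2{\min Q}\Big)\hel^2(P,Q).
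\]
\end{fact}

\begin{fact}\label{fact:cont}
If $t\ge1$ and $P,P'$ are distributions on at most $e^t$ points, then
\[|H(P)-H(P')|\le 7t\,\|P-P'\|_1+8e^{-t}\hel(P,P').\]
\end{fact}
\begin{proof}
On $(0,1]$, the derivative of $p\log p$ has absolute value at most
$1+\log(1/p)\le 7t+4e^{-3t/2}p^{-1/2}$. To see this for $p<e^{-6t}$, use
$\log(1/p)\le4p^{-1/4}$. Now integrate and apply Cauchy--Schwarz.
\end{proof}

\paragraph{Protocols and Decision Trees.}
A $k$-round protocol has $k$ alternating messages, after which the last recipient
announces an output. We count the output as a $(k+1)$st message of the transcript.
Every message has $d$ bits. Our trees sample any public coins at the start, so we
need only consider private coins.

Such a protocol is described by nonnegative \emph{weights}. A transcript prefix
$\tau$ has probability $A(\tau|x)B(\tau|y)$. Alice's weight $A$ is $1$ on the empty
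prefix and is unchanged by Bob's messages. When it is her turn, it equals the sum
of the weights of the one-message extensions. The same holds for $B$ with the roles
exchanged. Conversely, any such weights define a protocol, whose message
probabilities are ratios of successive weights.

A $k$-round decision tree is a randomized algorithm that queries $k$ sets of
coordinates of $z$, each set depending on the earlier answers. Let $\Rdt_k(f)$ be
the least worst-case total number of queries needed for error $1/3$. Let
$\Rcc_k(F)$ be the least message length of a $k$-round public-coin protocol for $F$
with error $1/3$.

\paragraph{Sources and Ladders.}
Fix $\kappa=1/200$. Let $(x,w)$ be a random pair in $\cX\times\cW$ with uniform
marginals, and put $(T\psi)(w)=\E[\psi(x)\mid w]$. We call $T$ a
\emph{$\kappa$-operator} if $\|T\psi\|\le\kappa\|\psi\|$ for every $\psi$ of mean
zero. To \emph{pass $x$ through $T$} is to sample $w$ given $x$. If the input has
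density $\phi$, the result has density $T\phi$.

\begin{definition}
A \emph{source} $\mu$ is a pair $\mu_0,\mu_1$ of distributions on a finite set
$\cX\times\cY$, both with uniform marginals. It encodes $z\in\bits^n$ by
$\mu_z=\mu_{z_1}\times\dots\times\mu_{z_n}$.

A \emph{ladder} of height $2k$ is a sequence of sources $\mu^0,\dots,\mu^{2k}$ with
the following property. For each $\ell<2k$, each player has a fixed random map from
inputs of level $\ell+1$ to inputs of level $\ell$. Applied independently, the two
maps turn $\mu^{\ell+1}_c$ into $\mu^\ell_c$, for both $c\in\bits$. For each map,
conditional expectation given the upper input is a $\kappa$-operator. Applying the
maps is called \emph{descending}.

The ladder is \emph{soft} if each of these operators has the form
$\frac12T+\frac12\E$, with $T$ a $\kappa$-operator.
\end{definition}

The noisy XOR sources with correlations $(\kappa/2)^{2(2k-\ell)}$ form a soft
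ladder. To descend, a player keeps a bit with probability $\kappa/2$ and
rerandomizes it otherwise. The bottom correlation is $\rho=400^{-4k}$. The next
lemma, proved in the appendix, supplies the other ladder we need.

\begin{lemma}\label{lem:ladder}
For some $r=2^{O(k)}$ there is a ladder of height $2k$ in which $\mu^0_c$ is
supported on $\IP_r^{-1}(c)$ for $c\in\bits$.
\end{lemma}

From now on, $C$ and $c_0$ denote positive constants that depend only on $k$ and the
ladder, and may change from line to line. The parameter $t$ is an integer, always
assumed larger than a suitable such constant.

\section{Main Theorem: Multi-Round Simulation}

\subsection{Some Basics}\label{sec:basics}

Fix a $\kappa$-operator $T$ from $\cX$ to $\cW$ and a number $0<\eta\le\frac12$. Let
$U=(1-\eta)T+\eta\E$, which is again a $\kappa$-operator.

Let $\theta$ be the supremum of $D(T\phi)/D(\phi)$ over densities $\phi\ne1$. Then
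$\theta<1$. Indeed, the ratio is at most $3\kappa^2$ when
$\|\phi-1\|_\infty\le\frac12$, by Fact~\ref{fact:div}. On the compact set where
$\|\phi-1\|_\infty\ge\frac12$ it is continuous. It is less than $1$ there, since
equality in Jensen's inequality would force $\phi(x)=T\phi(w)$ almost surely. Put
$\lambda=1+(1-\theta)/4$, so that $1<\lambda\le5/4$.

The \emph{leak} of $x\in\cX^J$ is a random string $L$ with independent coordinates.
With probability $\frac14$, the coordinate $L_j$ is $x_j$. Otherwise it is the result
of passing $x_j$ through $T$. It also records which case occurred. For a density
$\beta$ on $\cX^J$, let $\beta_L$ be the law of the leak of $x\sim\beta$. Define
\[
D_L(\beta)=D(\beta_L\|1_L),\qquad \Psi(\beta)=D(\beta)-\lambda D_L(\beta).
\]
On one coordinate, $D_L(\phi)=\frac14D(\phi)+\frac34D(T\phi)$. If $s$ is a randomized
function of $x$, with coins independent of those of the leak, then
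\begin{equation}\label{eq:split}
\E_s\Psi(\beta\mid s)=\Psi(\beta)+I(s;x)-\lambda I(s;L).
\end{equation}

Our first lemma shows that removing a biased coordinate lowers $\Psi$. Let
$\beta_j$ and $\beta_{-j}$ be the marginals of $\beta$ on coordinate $j$ and on the
other coordinates.

\begin{lemma}\label{lem:drop}
Let $x\sim\beta$, and let $\phi$ be the conditional density of $x_j$ given $x_{-j}$.
Put
\[
R=\E\|\phi-1\|_\infty^2,\qquad
R^\circ=\E\big[\|\phi-1\|^2\,\one\{\|\phi-1\|_\infty\le\tfrac12\}\big].
\]
Let $w$ be the result of passing $x_j$ through $T$. Then
\[
\text{\rm(a)}\ \ \Psi(\beta)-\Psi(\beta_{-j})\ge R^\circ/8+c_0R,\qquad
\text{\rm(b)}\ \ \Psi(\beta)-\E_w\Psi(\beta_{-j}\mid w)\ge c_0R.
\]
In particular, $0\le\Psi(\beta)\le D(\beta)$.
\end{lemma}
\begin{proof}
Let $\bar\phi=\E[\phi\mid L_{-j}]$. By the chain rule and convexity,
\begin{equation}\label{eq:chain}
\Psi(\beta)-\Psi(\beta_{-j})=\E D(\phi)-\lambda\E D_L(\bar\phi)
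\ge\E[D(\phi)-\lambda D_L(\phi)].
\end{equation}
The bracket is always at least $\frac12(1-\theta)D(\phi)$. When
$\|\phi-1\|_\infty\le\frac12$, Fact~\ref{fact:div} shows that it is at least
$(\frac{11}{16}\cdot\frac13-\kappa^2)\|\phi-1\|^2\ge\frac15\|\phi-1\|^2$. This gives
(a), since all norms on $\mathbb R^{\cX}$ are equivalent. Repeated use of (a) gives
$\Psi\ge0$.

For (b), we have $I(w;x_{-j})=\E D(T\phi)-D(T\beta_j)$ and
$I(w;L_{-j})=\E D(T\bar\phi)-D(T\beta_j)$. Let $\delta(\phi)=D(\phi)-D(T\phi)$. By
\eqref{eq:split} and the equality in \eqref{eq:chain}, the left side of (b) is
\[
\E\delta(\phi)-\tfrac\lambda4\E\delta(\bar\phi)-(\lambda-1)D(T\beta_j).
\]
The function $\delta$ is a conditional relative entropy, so it is convex. Also,
$\delta(\phi)\ge(1-\theta)D(\phi)$ and $D(T\beta_j)\le\E D(\phi)$. Hence the display
is at least $(\frac{11}{16}-\frac14)(1-\theta)\E D(\phi)\ge c_0R$.
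\end{proof}

\begin{definition}
A density $\beta$ is \emph{stable} if $\lambda D(\nu_L\|\beta_L)\le D(\nu\|\beta)$
for every density $\nu$ whose support lies in that of $\beta$.
\end{definition}

\begin{lemma}\label{lem:stable}
Every density $\beta$ is a finite mixture of stable densities $\beta'$, with
$\E\Psi(\beta')\le\Psi(\beta)$.
\end{lemma}
\begin{proof}
Choose a finite mixture equal to $\beta$ that minimizes $\E\Psi(\beta')$. One exists
by continuity of $\Psi$, compactness and Carath\'eodory's theorem. Let $\beta'$ be a
component of positive weight, and let $\nu$ be supported within its support. For
small $p>0$ we can split $\beta'=p\nu+(1-p)\beta''$. By \eqref{eq:split}, this
changes its value of $\Psi$, on average, by
$p\,[D(\nu\|\beta')-\lambda D(\nu_L\|\beta'_L)]+O(p^2)$. Minimality forces the
bracket to be nonnegative.
\end{proof}

Now let $W$ be obtained by passing each coordinate of $x$ through $U$. We can
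generate $W$ from the leak alone. If $L_j$ reveals $x_j$, we pass $x_j$ through $U$.
Otherwise we keep the symbol in $L_j$, except that with probability $\eta$ we
rerandomize it. The following lemma is proved in the appendix.

\begin{lemma}\label{lem:blowup}
Let $B\subseteq\cW^J$ and $F(L)=\Pr[W\in B\mid L]$. For every $x$,
\[
\E[\log F(L)\mid x]\ \ge\ C_1\log\Pr[W\in B\mid x],
\]
where $C_1$ is an absolute constant times $\log(|\cW|/\eta)$.
\end{lemma}

Set $\gamma=(\lambda-1)/(4C_1+8)$. Stability is a statement about averages. The next
lemma turns it into a power saving for every rare event.

\begin{lemma}\label{lem:rare}
Let $x\sim\beta$, where $\beta$ is stable.
\begin{enumerate}
\item[\rm(a)] If $A\subseteq\cX^J$ has probability $p$, then
$\E\big[\Pr[A\mid W]^2\big]\le3p^{1+\gamma}$.
\item[\rm(b)] Let $u=u(x)\ge0$ satisfy $\E u^2\le R$. If $K\ge1$, $h>0$ and
$h^2\ge KR$, then
\[
\E\Big[\E\big[u\,\one\{u>h\}\mid W\big]^2\Big]=O(\gamma^{-2}K^{-\gamma})\,R.
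\]
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), assume $0<p<1$ and put $q=p^\gamma$. Let $B$ be the set of strings $W$ with
$\Pr[A\mid W]>q$. Then $\Pr[B]\le p/q$. Let $A'=\{x\in A:\Pr[B\mid x]\ge q\}$. We have
\[
\E\big[\Pr[A\mid W]^2\big]\le qp+\Pr[x\in A,\,W\in B]\le2qp+\Pr[A'].
\]
So it suffices to show that $\Pr[A']<qp$. Suppose not, and let $\nu$ be $\beta$
conditioned on $A'$. Then $D(\nu\|\beta)\le(1+\gamma)\log(1/p)$. The variational
formula for relative entropy and Lemma~\ref{lem:blowup} give
\[
D(\nu_L\|\beta_L)\ge\E_\nu\log F(L)-\log\E_\beta F(L)
\ge\big(1-(C_1+1)\gamma\big)\log(1/p).
\]
Our choice of $\gamma$ ensures $\lambda(1-(C_1+1)\gamma)>1+\gamma$. This contradicts
stability.

For (b), let $p_i=\Pr[2^ih<u\le2^{i+1}h]$. Then $2^ih\sqrt{p_i}\le\sqrt R$ and
$p_i\le4^{-i}/K$. By (a) and the triangle inequality, the square root of the left
side is at most
\[
\sum_{i\ge0}2^{i+1}h\sqrt{3p_i^{1+\gamma}}
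\le2\sqrt{3R}\,K^{-\gamma/2}\sum_{i\ge0}2^{-i\gamma}.\qedhere
\]
\end{proof}

\subsection{Replacing One Coordinate}\label{sec:one}

We turn to the later messages. Let $\Gamma$ be a protocol with at most $k$ messages,
whose inputs are a single pair $(w,y)\in\cW\times\cY$. In the application, all its
other coordinates will have been fixed. Let $\nu=\mu^{\ell}_c$ and
$\nu^+=\mu^{\ell+1}_c$ be consecutive distributions of the ladder, with $\nu$ on
$\cW\times\cY$. Draw $(w^+,y^+)\sim\nu^+$, descend to $(w,y)$, and run $\Gamma$ to get
a transcript $\tau$. Define
\[
I_0=I(\tau;w,y),\qquad I^+=I(\tau;w^+,y^+),\qquad
\Delta=I_0-I^+=I(\tau;w,y\mid w^+,y^+).
\]
Thus $\Delta\le C$ is the entropy that the transcript gains if the descent is
regarded as private randomness.

Let $P_{w,y}$ be the law of $\tau$ on input $(w,y)$. Let $P_0$ be its average under
$\nu$, and $\bar P$ its average under \emph{independent} uniform inputs. For the
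prefix $\tau_i$ consisting of $i$ messages, write
\[
P_{w,y}(\tau_i)=\bar P(\tau_i)\,a_i(w)\,b_i(y),
\]
where $a_i$ and $b_i$ are the players' weights, normalized to be densities. Under
$\bar P$ these are martingales, and each changes only when its owner speaks. Call
their final values $a$ and $b$. A prefix is \emph{tame} if all the densities $a_i,b_i$
along it take values in $[\frac12,\frac32]$, and \emph{wild} otherwise.

For $\sigma>0$, define a clipped martingale $\tilde a_i$ starting at $0$, as follows.
Replace the increment $a_i-a_{i-1}$ by zero if its sup norm exceeds $\sigma$, and then
subtract the conditional mean given $\tau_{i-1}$. This uses Alice's weights only.
Define $\tilde b_i$ likewise. Both martingales have sup norm at most $2k\sigma$. Call
their final values $\tilde a$ and $\tilde b$. In the rest of this subsection,
expectations over transcripts refer to $\bar P$.

\begin{lemma}\label{lem:sens}
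Let $N=\|a-1\|+\|b-1\|$. Then $\E N^2\le C\Delta$ and $\Pr[\tau\text{ is wild}]\le
C\Delta$. If $\sigma$ is below a suitable constant $c_0$, then also
\[
\E\|a-1-\tilde a\|+\E\|b-1-\tilde b\|\le C\Delta/\sigma,\qquad
\E\|\tilde a\|^2+\E\|\tilde b\|^2\le70\Delta.
\]
\end{lemma}

It is important that the last constant does not depend on the alphabets.

\begin{proof}
Suppose that Alice speaks after $\tau_{i-1}$, and sends $m$ with probability $p(m|w)$.
Put $V_i=\sum_m\Var_w\sqrt{p(m|w)}$, for uniform $w$. Define $V_i$ symmetrically at
Bob's turns. By the chain rule, this prefix contributes to $\Delta$ the amount
\[
\E_{w^+,y^+,w,y}\big[P_{w,y}(\tau_{i-1})\,D(p(\cdot|w)\,\|\,Q)\big],
\]
where $Q$ depends only on the prefix and on $(w^+,y^+)$. If the prefix is tame, then
$P_{w,y}(\tau_{i-1})\ge\bar P(\tau_{i-1})/4$. Moreover,
\[
\E D(p(\cdot|w)\|Q)\ge\E\hel^2(p(\cdot|w),Q)
\ge\sum_m\E\Var\big(\sqrt{p(m|w)}\mid w^+\big)\ge(1-\kappa^2)V_i.
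\]
Therefore
\begin{equation}\label{eq:V}
\sum_i\E\big[V_i\,\one\{\tau_{i-1}\text{ is tame}\}\big]\le5\Delta.
\end{equation}

Fix a tame prefix at which Alice speaks. Under $\bar P$, the message $m$ has
probability $\bar p=\ang{a_{i-1},p(m|\cdot)}$. With $u=p(m|\cdot)/\bar p$, the
increment is $a_{i-1}(u-1)$. Since $u$ has mean $1$ under the density $a_{i-1}$,
\[
\bar p\,\|a_i-a_{i-1}\|^2\le\tfrac94\,\bar p\Var u
\le9\|u\|_\infty\Var_w\sqrt{p(m|w)}.
\]
We always have $\|u\|_\infty\le2|\cW|$. By \eqref{eq:V}, the increments made from tame
prefixes, by either player, thus have total mean square at most $C\Delta$. Apply
Chebyshev's inequality to the martingales stopped at the first wild prefix. This gives
$\Pr[\tau\text{ is wild}]\le C\Delta$. All increments are bounded by $C$, so the total
mean square of \emph{all} increments is at most $C\Delta$. Orthogonality of increments
gives $\E N^2\le C\Delta$.

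A discarded increment has norm at least $\sigma/C$. Hence the discarded increments
have total expected norm at most $C\Delta/\sigma$, and centering at most doubles this.

Finally, let $\sigma\le\frac14$. An increment that is kept, and is made from a tame
prefix, has $\|u\|_\infty\le\frac32$. By \eqref{eq:V}, such increments have total mean
square at most $9\cdot\frac32\cdot5\Delta=67.5\Delta$. Kept increments from wild
prefixes add at most $k\sigma^2C\Delta\le\Delta$. Centering does not increase mean
squares.
\end{proof}

We now compare two experiments. Let $0<h\le t^{-4}$, and put
\begin{equation}\label{eq:params}
\sigma=t^2h,\qquad \pi=(4k\sigma)^2/1000.
\end{equation}
Let $v=v^\circ+v^\bullet$, where $v^\circ$ and $v^\bullet$ are mean-zero functions on
$\cW$, $\|v^\circ\|_\infty\le h$, and $1+v\ge0$. Let $(M\psi)(w)=\E_\nu[\psi(y)\mid w]$.
The operator $M$ increases neither $L^2$ norms nor sup norms.

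\medskip\noindent\emph{Experiment 1.}
Draw $(w,y)$ from the distribution $(1+v(w))\,\nu(w,y)$ and run $\Gamma$.

\medskip\noindent\emph{Experiment 2.}
With probability $1-\pi$, draw $(w^+,y^+)\sim\nu^+$. The players descend privately and
run $\Gamma$. With probability $\pi$, draw a uniform $w_0\in\cW$, a uniform player, and
a sign $s=\pm1$ with mean $(8k\sigma/\pi)\,v^\circ(w_0)$. Then draw $\tau$ from
$\bar P\cdot(1+s\xi)$, where
\[
\xi=\frac{\tilde a(w_0)}{4k\sigma}\ \text{ if the player is Alice},\qquad
\xi=\frac{(M\tilde b)(w_0)}{4k\sigma}\ \text{ if the player is Bob}.
\]

\medskip
The mean of $s$ is $O(t^{-2})$, so $s$ is well defined. The law $\bar P\cdot(1+s\xi)$
is realized by a protocol, which we call the \emph{tilted protocol}. Both players
average their weights over a uniform input. The chosen player then multiplies the
weight of each prefix by the corresponding value of the martingale $1+s\xi$. This
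martingale is at least $\frac12$, and changes only at that player's turns, so the new
weights are valid. Each player needs only his or her own original weights, the public
choices, and $\nu$.

Let $P$ and $P'$ be the laws of $\tau$ in the two experiments. Let $I_1=I(\tau;w,y)$ in
the first. Let $I_2=I(\tau;\omega)$ in the second, where $\omega$ is either
$(w^+,y^+)$ or the triple $(w_0,\text{player},s)$.

\begin{lemma}[Replacement]\label{lem:replace}
Let $\err=t^{-2}\Delta+\|v^\bullet\|_\infty\sqrt\Delta$. Then
\[
\|P-P'\|_1\le C\,\err,\qquad
\hel^2(P,P')\le C(\sigma^2+\|v^\bullet\|_\infty^2)\Delta,\qquad
I_1-I_2\ge\Delta/2-C\,\err.
\]
\end{lemma}
\begin{proof}
The marginals of $\nu$ are uniform and $v$ has mean zero. Expanding the products gives
\begin{align*}
P_0-\bar P&=\bar P\,\E_\nu[(a-1)(b-1)],\\
P-P_0&=\bar P\,\big(\ang{v,\,a-1+M(b-1)}+\E_\nu[v\,(a-1)(b-1)]\big),\\
P'-P_0&=\pi(\bar P-P_0)+\bar P\,\ang{v^\circ,\,\tilde a+M\tilde b}.
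\end{align*}
In particular, $|P_0-\bar P|\le\bar PN^2$. Note also that $N\le C$. Subtracting the last
two lines and using Lemma~\ref{lem:sens}, we get
\[
\|P-P'\|_1\le C\big(h\Delta/\sigma+h\Delta+\pi\Delta+\|v^\bullet\|_\infty\sqrt\Delta\big)
\le C\,\err.
\]

For the second claim, let $\chi=\sum_\tau\E_\nu(P_{w,y}-P_0)^2/P_0$, summed over the
support of $P_0$. On tame transcripts, $P_0\ge\bar P/4$ and
$|P_{w,y}-P_0|\le C\bar PN$. A wild transcript contributes at most $CP_0\le C\bar P$,
because $P_{w,y}\le CP_0$ on the support of $\nu$. Hence $I_0\le\chi\le C\Delta$.
Cauchy--Schwarz now gives $\hel^2(P,P_0)\le\|v\|^2\chi\le C\|v\|_\infty^2\Delta$. To
bound $\hel^2(P',P_0)$, use
\[
(P'-P_0)^2/P_0\le C\bar P\,\big(\pi^2N^4+h^2\|\tilde a\|^2+h^2\|\tilde b\|^2\big)
\]
on tame transcripts, and $|P'-P_0|\le C\sigma^2\bar P$ on wild ones. The total is at
most $C\sigma^2\Delta$. The triangle inequality for $\hel$ proves the second claim.

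For the third, recall that $I(\tau;\omega)=\min_Q\E D(P_\omega\|Q)$, where $P_\omega$ is
the law of $\tau$ given $\omega$. The same formula for Experiment 1 gives
\[
I_1\ge(1-\|v\|_\infty)I_0\ge I_0-C\,\err.
\]
For Experiment 2, take $Q=(1-\sigma)P_0+\sigma\bar P$. The first branch contributes at
most
\[
I^++D(P_0\|Q)\le I^++\sigma\sum(P_0-\bar P)^2/\bar P\le I^++C\sigma\Delta.
\]
In the second branch, use $Q\ge\sigma\bar P$ everywhere, and $Q\ge\bar P/4$ on tame
transcripts:
\[
D\big(\bar P(1+s\xi)\,\|\,Q\big)
\le2\sum\frac{(\bar P-Q)^2}{Q}+2\sum\frac{\bar P^2\xi^2}{Q}
\le C\Delta/\sigma+8\E\xi^2.
\]
Averaged over $w_0$ and the player, $\pi\E\xi^2\le35\Delta/1000$ by
Lemma~\ref{lem:sens}. Thus $I_2\le I^++0.28\Delta+C\sigma\Delta$. Since
$I_0-I^+=\Delta$ and $\sigma\le t^{-2}$, the claim follows.
\end{proof}

\subsection{The Round Elimination Lemma}

Section~\ref{sec:basics} needs some full-support noise, which an exact gadget does
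not provide. The following lemma, proved in the appendix, lets us add a little.

\begin{lemma}\label{lem:noise}
Let $\alpha\le e^{2t}$ be a density on $\cX^n$, let $T$ be a $\kappa$-operator, and let
$U=(1-t^{-3})T+t^{-3}\E$. Then the distributions with densities $T^{\otimes n}\alpha$
and $U^{\otimes n}\alpha$ are at total variation distance $O(1/t)$.
\end{lemma}

Let $T_0$ be the first speaker's operator between levels $\ell$ and $\ell+1$. If the
ladder is soft, take $\eta=\frac12$ and choose $T$ so that $U=T_0$. Otherwise take
$T=T_0$ and $\eta=t^{-3}$. Let $\gamma$ be as in Section~\ref{sec:basics}, and set
\[
K=t^{6/\gamma}.
\]
Thus $K\le\exp(C\log^2t)$ in general. For the noisy XOR ladder, $\gamma$ is an absolute
constant.

\begin{lemma}[Round Elimination]\label{lem:elim}
Let $t\ge kd$ and $\ell+2\le2k$. Let $\Pi$ be a protocol on $n$ coordinates of level
$\ell$, with at most $k+1$ messages of $d$ bits. There is a randomized procedure that
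queries one batch of at most $t^{11}K$ bits of $z$ and outputs a pair $(m,\Pi')$. Here
$\Pi'$ is a protocol on level $\ell+2$ with one message fewer, still of $d$ bits each.
For every $z$, the string $m$ followed by the transcript of $\Pi'$ on $\mu_z^{\ell+2}$
is within total variation distance $C/t$ of the transcript of $\Pi$ on $\mu^\ell_z$.
\end{lemma}

\begin{proof}
Say that Alice speaks first, and sends $m$ with probability $p(m|x)$. Her input is
uniform, so we can sample $m$ from its law $p(m)$ without queries. Let
$\alpha=p(m|\cdot)/p(m)$. Except with probability $1/t$, we have
$\alpha\le t2^d\le e^{2t}$. Fix such an $m$; for the other values, output anything.

View $\Pi$ as a protocol on level $\ell+1$, in which the players first descend
privately. Let $\Gamma$ be its continuation after $m$. Given $m$, Alice's new input $W$
has density $T_0^{\otimes n}\alpha$, and Bob's input is drawn from $\mu^{\ell+1}_z$
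conditioned on $W$. We replace this density by $U^{\otimes n}\alpha$. That changes
nothing if the ladder is soft, and costs $O(1/t)$ otherwise, by Lemma~\ref{lem:noise}.

\paragraph{States.}
A \emph{state} consists of disjoint sets $J,J^+\subseteq[n]$, a density $\beta$ on
$\cX^J$, and a protocol $\Gamma$. The inputs of $\Gamma$ are of level $\ell+1$ on $J$ and
of level $\ell+2$ on $J^+$. For a given $z$, a state is \emph{run} as follows. Draw
$x\sim\beta$. For $j\in J$, pass $x_j$ through $U$ to get $W_j$, and draw $Y_j$ from
$\mu_{z_j}^{\ell+1}$ conditioned on $W_j$. For $j\in J^+$, draw an independent pair from
$\mu^{\ell+2}_{z_j}$. Then run $\Gamma$. Note that $\Gamma$ does not see $x$.

We start with $J=[n]$, $J^+=\emptyset$ and $\beta=\alpha$. While $J$ is nonempty, we
perform the following step. When $J$ is empty we output $\Pi'=\Gamma$, which ignores the
coordinates outside $J^+$.

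\paragraph{One step.}
Replace $\beta$ by a random stable component, as in Lemma~\ref{lem:stable}. Let $j$ be
the least element of $J$. Let $\phi,R,R^\circ$ be as in Lemma~\ref{lem:drop}, and put
\[
h=\max\{\sqrt{KR},\ t^{-4}n^{-1/2}\}.
\]
Remove $j$ from $J$ in one of two ways.

\emph{Large step: $h>t^{-4}$.} Draw $w$ with density $T\beta_j$, and replace $\beta$ by
$\beta_{-j}$ conditioned on $w$. Obtain $W_j$ by rerandomizing $w$ with probability
$\eta$. Query $z_j$, draw $Y_j$ given $W_j$, and hard-wire this pair into $\Gamma$.

\emph{Small step: $h\le t^{-4}$.} Define $\sigma$ and $\pi$ by \eqref{eq:params}. As
functions of $x_{-j}$, put
\[
v^\circ_x=U(\phi-1)\,\one\{\|\phi-1\|_\infty\le h\},\qquad
v^\bullet_x=U(\phi-1)\,\one\{\|\phi-1\|_\infty>h\}.
\]
With probability $1-\pi$, replace $\beta$ by $\beta_{-j}$, add $j$ to $J^+$, and let the
players of $\Gamma$ descend privately on coordinate $j$.

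With probability $\pi$, draw a uniform $w_0$ and a uniform player. Draw
$x_{-j}\sim\beta_{-j}$ and a sign $s$ with mean $(8k\sigma/\pi)\,v^\circ_x(w_0)$.
Discard $x_{-j}$, and replace $\beta$ by $\beta_{-j}$ conditioned on $s$. Query $z_j$.
For every value of the other inputs, replace $\Gamma$ by its tilted protocol in
coordinate $j$. The result is a protocol, because each player's new weights depend only
on that player's other inputs.

\paragraph{The queries.}
The evolution of $\beta$, and the set of queried coordinates, depend on neither $z$ nor
$\Gamma$. So all queries can be made in one batch, and $\Pi'$ can be built afterwards.

Every step lowers $\Psi$ by at least $c_0R$ in expectation. Splitting into stable
components does not raise it. For a large step, the claim is Lemma~\ref{lem:drop}(b).
In a small step, $I(s;x_{-j})$ is at most the mean square of the conditional mean of
$s$. By \eqref{eq:split}, the expected increase of $\Psi$ due to the sign is thus at most
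\[
\pi\,(8k\sigma/\pi)^2\,\E\|v_x^\circ\|^2\le4000\,\kappa^2R^\circ\le R^\circ/8,
\]
and Lemma~\ref{lem:drop}(a) pays for it. Since $\Psi\ge0$ and $\Psi(\alpha)\le2t$, summing
over all steps gives
\begin{equation}\label{eq:R}
\E\sum R\le Ct.
\end{equation}
A large step has $t^8KR>1$, and a small step has $\pi\le C(t^4KR+1/n)$. Hence the
expected number of queries is at most $Ct^9K$. If it exceeds $t^{11}K$ we abort, before
making any query. This happens with probability at most $C/t^2$.

\paragraph{The error.}
Fix $z$, and consider the process without the abort. For a state, let $\Phi$ be the
entropy of the transcript in its run, conditioned on all inputs of $\Gamma$. Then
$0\le\Phi\le t$. Splitting and large steps only condition the run on random variables.
On average they change neither the law of the transcript nor $\Phi$.

Consider a small step. Condition on the inputs of $\Gamma$ outside coordinate $j$. Their
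law is the same before the step and, on average, after it. They depend on $x$ only
through $W_{J\setminus j}$. Under this conditioning, the run before the step is
Experiment 1, and the step followed by the run is Experiment 2, with
\[
v^\circ=\E[v^\circ_x\mid W_{J\setminus j}],\qquad
v^\bullet=\E[v^\bullet_x\mid W_{J\setminus j}].
\]
Apply Lemma~\ref{lem:rare}(b) to $u=\|\phi-1\|_\infty$, and use Jensen's inequality to
drop the conditioning on $W_j$. Since $K^{-\gamma}=t^{-6}$ and $1/\gamma\le C\log t$, we
obtain
\begin{equation}\label{eq:hidden}
\E\|v^\bullet\|_\infty^2\le t^{-4}R.
\end{equation}

Let $S=\E\sum\Delta$. Here and below, sums are over small steps, and expectations cover
both the procedure and the conditioned inputs. Note that $S$ is finite. By \eqref{eq:R},
\eqref{eq:hidden}, Lemma~\ref{lem:replace} and Cauchy--Schwarz,
\begin{equation}\label{eq:errsum}
\E\sum\err\le Ct^{-2}\big(S+\sqrt{tS}\big),\qquad
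\E\sum\hel(P,P')\le C\sqrt{t^5KS}.
\end{equation}
A small step changes $\Phi$, on average, by the expectation of
$(H(P')-I_2)-(H(P)-I_1)$. There are at most $2^{kd}\le e^t$ transcripts. So
Lemma~\ref{lem:replace} and Fact~\ref{fact:cont} give
\[
t\ \ge\ S/2-Ct^{-1}\big(S+\sqrt{tS}\big)-Ce^{-t}\sqrt{t^5KS}.
\]
For large $t$ we have $e^{-2t}t^5K\le1$, and it follows that $S\le Ct$. Now
\eqref{eq:errsum} gives $\E\sum\err\le C/t$. By Lemma~\ref{lem:replace}, all the steps
together move the law of the transcript by at most $C/t$.
\end{proof}

\subsection{The Simulation}

\begin{theorem}[Multi-Round Simulation]\label{thm:main}
Fix $k$ and a ladder of height $2k$. There is a constant $C$ such that the following
holds for all $n$, all $d$, and all integers $t\ge\max\{C,kd\}$. For every $k$-round
protocol with $d$-bit messages, there is a $k$-round decision tree with at most
$\exp(C\log^2t)$ queries whose output on every $z\in\bits^n$ is within total variation
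distance $C/t$ of the transcript on $\mu^0_z$.

For the noisy XOR ladder, the number of queries is at most $t^{C_2}$, where $C_2$ is an
absolute constant.
\end{theorem}
\begin{proof}
Apply Lemma~\ref{lem:elim} at levels $0,2,\dots,2k-2$. Each application uses one batch
of queries and produces one message. What remains is a protocol with a single message.
Its sender's input is uniform for every $z$, so this message can be sampled without
queries. The errors add up to at most $C/t$, and each of the $k$ batches has size at
most $t^{11}K$.
\end{proof}

Together with Lemma~\ref{lem:ladder}, this proves Theorem~\ref{thm:informal}.

\section{Some Consequences}

\begin{corollary}[Constant-Size Gadget]\label{cor:ip}
For every $k$ there are $r=2^{O(k)}$ and $C$ such that every partial Boolean function
$f$, on any number of variables, satisfies
\[
\Rdt_k(f)\le\exp\big(C\log^2(2+\Rcc_k(f\circ\IP_r))\big).
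\]
\end{corollary}
\begin{proof}
Use the ladder of Lemma~\ref{lem:ladder}. Every input in the support of $\mu^0_z$
encodes $z$. Theorem~\ref{thm:main}, with $t$ a large constant multiple of $d$, gives a
tree with error at most $\frac13+0.01$. Take the majority of a constant number of
parallel runs.
\end{proof}

The same argument applies to relations, with an additive loss of $0.01$ in the error. It
also applies to every gadget that contains $\IP_r$ as a submatrix, including index and
disjointness gadgets of constant size.

In the other direction, a $k$-round tree with $q$ queries yields a $k$-round protocol with
$O(rq)$-bit messages. In each round, the speaker sends the answers to the previous batch,
together with his or her inputs for the current batch. So the number of rounds in
Corollary~\ref{cor:ip} is the right one.

Next, let $\rho=400^{-4k}$. Let $g_N$ be the Gap-Hamming gadget on $N$-bit strings, with
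value $0$ at distance at most $(\frac12-\frac\rho4)N$ and value $1$ at distance at least
$(\frac12+\frac\rho4)N$. Its randomized cost is $O(\rho^{-2})$, whatever $N$ is.

\begin{corollary}[Gap-Hamming Gadget]\label{cor:ghd}
Fix $k$, and let $N\ge8\rho^{-2}\log(100n)$. For partial Boolean functions $f$ on $n$
bits, $\Rcc_k(f\circ g_N)$ and $\Rdt_k(f)$ are polynomially related. The exponent is an
absolute constant, and there is no dependence on $n$ or $N$.
\end{corollary}
\begin{proof}
Repeat each bit of $z$ exactly $N$ times, and take the $\rho$-noisy XOR encoding. By
Hoeffding's inequality, this is a valid $g_N$-encoding of $z$ except with probability
$ne^{-\rho^2N/8}\le0.01$. Apply the second part of Theorem~\ref{thm:main} and amplify.
Conversely, each query of a $q$-query tree can be answered by sampling
$O(\rho^{-2}\log(q+2))$ positions of the gadget.
\end{proof}

Finally, a $p$-pass streaming algorithm gives a protocol with $2p-1$ rounds. Thus, on
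noisy data, small space is no stronger than sampling, up to a polynomial.

\begin{corollary}[Data Streams]
Fix $p$, and let $\rho=400^{-4(2p-1)}$. Suppose that a $p$-pass algorithm with $d$ bits of
space reads $x$ and then $y$, where $(x,y)$ is the $\rho$-noisy XOR encoding of $z$. Then
its final memory state can be sampled, up to distance $0.01$ for every $z$, with
$(d+1)^{O(1)}$ queries to $z$ in $2p-1$ batches. \qed
\end{corollary}

\section{Concluding Remarks}

For a constant number of rounds, protocols can be replaced by decision trees even when the
gadget is fixed. Conjecture~\ref{conj} remains open, and our proof leaves three gaps.

First, each round uses two levels of the ladder, so the gadget grows with $k$. Second, the
quasi-polynomial loss for exact gadgets comes only from the factor $\log(1/\eta)$ in
Lemma~\ref{lem:blowup}. A substitute for Lemma~\ref{lem:rare} with constant $\gamma$ for
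operators without full support would make Corollary~\ref{cor:ip} polynomial. Third, we
oversample each coordinate by a large factor in order to neglect the clipped terms. A
linear bound would have to account for those terms exactly.

\appendix
\section{Proofs of Technical Lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:ladder}]
Let $q=2/\kappa^2$, $s=q^{2k}$ and $r=2s+20$. At level $\ell$, each player holds a linearly
independent tuple of $q^\ell$ vectors in $\mathbb F_2^r$. To descend, cut the tuple into
$q$ consecutive blocks and keep a random one.

For the top level, start from $x_i=e_i$ and $y_i=e_{s+i}+c\,(e_1+\dots+e_s)$, for
$1\le i\le s$. Both tuples are independent, and every $x_i$ has inner product $c$ with
every $y_{i'}$. Apply a uniform invertible matrix to the first tuple, and its inverse
transpose to the second. This defines $\mu^{2k}_c$, and descending defines the lower
levels. All marginals are uniform, and $\mu^0_c$ is supported on $\IP_r^{-1}(c)$.

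It remains to bound the operators. Let $\psi$ be a mean-zero function at level $\ell$.
Then $T\psi$ is the average of $\psi$ over the $q$ blocks. Two distinct blocks are
distributed as two independent uniform level-$\ell$ tuples, conditioned on their spans
meeting trivially. Given either tuple, this condition fails with a probability
$\delta\le2^{2s-r}=2^{-20}$ that does not depend on the tuple. The unconditioned
correlation is zero, and the correlation given failure is at most $\|\psi\|^2$ in absolute
value. So the correlation between two blocks is at most $2\delta\|\psi\|^2$. Hence
$\|T\psi\|^2\le(1/q+2\delta)\|\psi\|^2\le\kappa^2\|\psi\|^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:blowup}]
Fix $x$, and first consider one coordinate. Let $N_L$ be the law of $W$ given $L$, and
$P$ the law of $W$ given $x$. Every entry of $N_L$ is at least $\eta/|\cW|$. We claim that
for every distribution $\nu$ on $\cW$ there are distributions $Q_L$ with
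\begin{equation}\label{eq:couple}
\E_LQ_L=\nu,\qquad \E_LD(Q_L\|N_L)\le C_1D(\nu\|P).
\end{equation}

Put $\delta=\sum(\frac34P-\nu)_+$ and $\nu'=(\nu-\frac34P)_+/(\frac14+\delta)$. Then $\nu'$
is a distribution. If $L$ reveals $x$, let $Q_L=\nu'$. Otherwise draw $w\sim N_L$, keep it
with probability $\min\{1,4\nu(w)/(3P(w))\}$, and on rejection draw from $\nu'$. The kept
samples have total law $\min\{\nu,\frac34P\}$, and rejection has overall probability
$\delta$. So $\E_LQ_L=\nu$.

For $u\ge0$ we have the elementary inequalities
\[
(\tfrac34-u)_+\le64(\sqrt u-1)^2,\qquad \big|\sqrt{(4u-3)_+}-1\big|\le8|\sqrt u-1|.
\]
Apply them with $u=\nu(w)/P(w)$. By the first, the leaks that do not reveal $x$ contribute
at most $2\delta\le128\hel^2(\nu,P)$ to $\E_L\hel^2(Q_L,N_L)$. For the leak that reveals
$x$, we have $N_L=P$. Normalizing a vector at most doubles its distance to a unit vector,
so the second inequality gives $\hel(\nu',P)\le16\hel(\nu,P)$. Thus
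$\E_L\hel^2(Q_L,N_L)=O(\hel^2(\nu,P))$, and \eqref{eq:couple} follows from
Fact~\ref{fact:div}.

Now take all coordinates, and assume that $B$ is nonempty. Let $\nu$ be the law of $W$
given $x$ and the event $W\in B$. Draw the leak $L$. Then generate $W'_1,W'_2,\dots$ in
order, drawing $W'_j$ from the distribution $Q_{L_j}$ that \eqref{eq:couple} provides for
the target $\nu(\cdot\mid W'_{<j})$. Since $L_j$ is independent of $W'_{<j}$, the string
$W'$ has law $\nu$. In particular, it lies in $B$ almost surely. So, for each $L$, the
relative entropy of the law of $W'$ given $L$ with respect to the law of $W$ given $L$ is
at least $\log(1/F(L))$. By the chain rule and \eqref{eq:couple}, its expectation is at
most $C_1$ times the relative entropy of $\nu$ with respect to the law of $W$ given $x$.
The latter equals $\log(1/\Pr[W\in B\mid x])$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:noise}]
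Write $T^{\otimes n}\alpha=\sum_iF_i$, where $F_i$ is the part of degree $i$ in the
orthogonal (Efron--Stein) decomposition. For $0\le u\le1$, the function
$F^{(u)}=\sum_iu^iF_i$ is a density: it results from rerandomizing each coordinate with
probability $1-u$. We must compare $F^{(1)}$ with $F^{(1-t^{-3})}$.

The operator $T^{\otimes n}$ preserves degrees, and has norm at most $\kappa^i$ in degree
$i$. So the terms with $i>4t$ have total $L^2$ norm at most $\kappa^{4t}e^{2t}\le e^{-t}$.
For any function $\psi$ with $|\psi|\le1$, the polynomial
$\sum_{i\le4t}u^i\ang{\psi,F_i}$ is therefore bounded by $2$ on $[0,1]$. By Markov's
inequality for polynomials, its derivative on $[0,1]$ is at most $4(4t)^2$ in absolute
value. Hence
\[
\big|\ang{\psi,F^{(1)}-F^{(1-t^{-3})}}\big|\le64/t+2e^{-t}.\qedhere
\]
\end{proof}

\end{document}
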